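\documentclass[12pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{claim}[theorem]{Claim}

\newenvironment{proofofclaim}{\noindent{\itshape Proof of Claim.}}{\hfill$\dashv$\par\medskip}

\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\pcf}{pcf}
\DeclareMathOperator{\ran}{ran}
\newcommand{\GCH}{\mathsf{GCH}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\rest}{\mathbin{\upharpoonright}}
\newcommand{\lex}{<_{\mathrm{lex}}}
\newcommand{\seq}[2]{\langle #1 \mid #2\rangle}
\newcommand{\set}[2]{\{#1 \mid #2\}}
\newcommand{\ext}[2]{#1{}^\frown\langle #2\rangle}
\newcommand{\stick}{\mathord{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise1.1ex\hbox{$\bullet$}}}}

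\begin{document}
\title{Successors of Singular Cardinals and Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $2^\lambda = \lambda^+$ implies $\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2$ for every singular cardinal $\lambda$. Hence under $\GCH$ the unbalanced Erd\H{o}s--Rado theorem is optimal at every successor cardinal, which settles the $\GCH$ case of a question of Raghavan and Todor\v{c}evi\'c. For strong limit cardinals $\lambda < \aleph_\lambda$ no assumption on $2^\lambda$ is needed. Moreover, $\aleph_{\omega + 1} \nrightarrow (\aleph_{\omega + 1}, \omega + 2)^2$ holds whenever the unbounding number or the stick number at $\aleph_n$ is at most $\aleph_{\omega + 1}$ for infinitely many $n$.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the ordinals $\alpha$ for which $\lambda^+ \rightarrow (\lambda^+, \alpha)^2$ holds when $\lambda$ is singular. Our starting points are the papers of Chen, Garti and Weinert \cite{CGW} and of Raghavan and Todor\v{c}evi\'c \cite{RT}. Background on the partition calculus can be found in \cite{EHMR, HL}, and on singular cardinals in \cite{AM, Ei}.

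For ordinals $\alpha$, $\beta$ and $\gamma$, the relation
\begin{align}
\gamma \rightarrow (\beta, \alpha)^2
\end{align}
says that every graph on $\gamma$ has an independent set of order-type $\beta$ or a clique of order-type $\alpha$. A crossed arrow denotes its failure. For cardinals $\mu$ and $\theta$, the relation
\begin{align}
\mu \nrightarrow [\mu]^2_\theta
\end{align}
says that some colouring $c : [\mu]^2 \to \theta$ takes all $\theta$ colours on the pairs from any set of size $\mu$. We write $c(\tau, \sigma)$ for $c(\{\tau, \sigma\})$ when $\tau < \sigma$.

Three cardinal characteristics will appear.
\begin{enumerate}
\item For regular $\mu$, the \emph{unbounding number} $\mathfrak{b}_\mu$ is the least size of a subset of ${}^\mu\mu$ which has no upper bound under eventual domination.
\item The \emph{stick number} $\stick(\theta)$ is the least size of a family of sets of size $\theta$ such that every unbounded subset of $\theta^+$ includes one of them.
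\item The \emph{covering number} $\cf([\lambda]^\theta)$ is the least size of a family of subsets of $\lambda$ of size $\theta$ such that every subset of $\lambda$ of size $\theta$ is included in one of them.
\end{enumerate}

We turn to the background of our results. Improving on the Dushnik--Miller Theorem \cite{DM}, Erd\H{o}s and Rado proved for every infinite cardinal $\lambda$ that
\begin{align}
\label{ER}
\lambda^+ \rightarrow (\lambda^+, \log_\lambda(\lambda^+) + 1)^2, \quad \text{where } \log_\lambda(\lambda^+) := \min\set{\nu}{\lambda^\nu > \lambda},
\end{align}
cf.\ \cite{ER, EHMR}. If $\GCH$ holds or $\lambda$ is a strong limit, then $\log_\lambda(\lambda^+) = \cf(\lambda)$. The following limits on improving \eqref{ER} are known.

\begin{fact}
\label{previous}
Let $\lambda$ be an infinite cardinal.
\begin{enumerate}
\item \label{hajnal} (Hajnal \cite{Ha}) If $\lambda$ is regular and $2^\lambda = \lambda^+$, then $\lambda^+ \nrightarrow (\lambda^+, \lambda + 2)^2$.
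\item \label{todorcevic} (Todor\v{c}evi\'c, cf.\ \cite[Section 1]{RT}) If $\lambda$ is singular and $2^\lambda = \lambda^+$, then $\lambda^+ \nrightarrow (\lambda^+, \lambda + 2)^2$.
\item (Chen, Garti and Weinert \cite{CGW}) If $\lambda$ is regular and $\stick(\lambda) = \lambda^+$, then $\lambda^+ \nrightarrow (\lambda^+, \lambda + 2)^2$.
\item \label{suslin} (Raghavan and Todor\v{c}evi\'c \cite{RT}) If there is a $\lambda^+$-Suslin tree, then $\lambda^+ \nrightarrow (\lambda^+, \log_\lambda(\lambda^+) + 2)^2$.
\end{enumerate}
\end{fact}

Raghavan and Todor\v{c}evi\'c ask in \cite[Section 1]{RT} when $+1$ can be replaced by $+2$ in \eqref{ER}. They point out that even under $\GCH$ the classical results decide this only for regular $\lambda$. For $\lambda = \aleph_\omega$, say, \eqref{ER} provides a clique of order-type $\omega + 1$, while Fact \ref{previous}\eqref{todorcevic} only excludes $\aleph_\omega + 2$. To our knowledge Fact \ref{previous}\eqref{suslin} was the best result on this problem.

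We show that $2^\lambda = \lambda^+$ implies
\begin{align}
\label{goal}
\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2
\end{align}
for every singular $\lambda$ (Theorem \ref{gch}). So under $\GCH$ the answer to the question is ``never'' (Corollary \ref{gch corollary}).

We then remove the assumption on $2^\lambda$: relation \eqref{goal} holds for every singular strong limit cardinal $\lambda < \aleph_\lambda$ (Corollary \ref{strong limit}). For $\lambda = \aleph_\omega$ it suffices that $\min(\mathfrak{b}_{\aleph_n}, \stick(\aleph_n)) \leqslant \aleph_{\omega + 1}$ for infinitely many $n$ (Theorems \ref{unbounding} and \ref{stick}). We do not decide whether \eqref{goal} is provable in $\ZFC$ for all singular $\lambda$. The last section describes the remaining cases.

Our method comes from \cite[Theorem 3.1]{CGW}, which refines Hajnal's construction. One guesses a well-chosen subset of a prospective independent set, and joins each vertex to a point of every suitable earlier guess while keeping neighbourhoods almost disjoint. For singular $\lambda$ this is not enough, as a set of size less than $\lambda$ can hold a clique of order-type $\cf(\lambda)$. We therefore treat the guesses in $\cf(\lambda)$ batches, a device going back to \cite{EHR}, and make each batch free of long cliques by means of a lexicographic order, in the manner of Sierpi\'nski \cite{Si}. A long clique then has to converge to each of its later common neighbours. Convergence is used in a similar way in \cite[Chapter 2]{To89} and in \cite{RT}.

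When guessing is not available, we follow \cite[Theorem 2.7]{CGW} in combining a scale with an Aronszajn sequence. A substitute for the latter is obtained from Todor\v{c}evi\'c's walks \cite{To87}.

\section{Partition Relations from Guessing}

Throughout, $\lambda$ is a singular cardinal and $\kappa = \cf(\lambda)$. A subset of $\lambda^+$ is \emph{large} if it has size $\lambda^+$. Given a graph on $\lambda^+$, we let $B_\beta$ be the set of neighbours of $\beta$ which are smaller than $\beta$.

For distinct sequences of ordinals $f$ and $g$ of the same length, $\Delta(f, g)$ is the first place where they differ, and $f \lex g$ means that $f$ is smaller there. Suppose that a sequence $f_\alpha$ has been attached to each $\alpha \in X$. For a sequence $t$ of length $i$ we put
\begin{align*}
X_t := \set{\alpha \in X}{t \subsetneq f_\alpha} \quad \text{and} \quad S(X, t) := \set{f_\alpha(i)}{\alpha \in X_t}.
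\end{align*}
A large set $X$ is \emph{pruned} if every $X_t$ is empty or large. If the $f_\alpha$ have at most $\lambda$ proper initial segments altogether, then every large set $X$ has a pruned subset: remove all those $X_t$ which are not large.

\begin{definition}
Let $\seq{f_\alpha}{\alpha < \lambda^+}$ be a sequence in ${}^\kappa\lambda$. It \emph{controls} a graph on $\lambda^+$ if the following hold for every $\beta < \lambda^+$.
\begin{enumerate}
\item[(C1)] If $\alpha \in B_\beta$, then $f_\beta \lex f_\alpha$.
\item[(C2)] If $s \in {}^{<\kappa}\lambda$ and $s \nsubseteq f_\beta$, then for some $j < \kappa$ the map $\alpha \mapsto f_\alpha \rest j$ is injective on $(B_\beta)_s$.
\end{enumerate}
\end{definition}

\begin{lemma}
\label{stabilise}
Let $\seq{x_\zeta}{\zeta < \kappa}$ be a $\lex$-decreasing sequence in ${}^\rho\lambda$. If $j \leqslant \rho$ and $j < \kappa$, then $\seq{x_\zeta \rest j}{\zeta < \kappa}$ is eventually constant.
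\end{lemma}

\begin{proof}
We use induction on $j$. On a final segment of $\kappa$ where $x_\zeta \rest j$ is constant, the ordinals $x_\zeta(j)$ are non-increasing, so they are eventually constant. At limit stages we use the regularity of $\kappa$.
\end{proof}

\begin{lemma}
\label{no clique}
A controlled graph has no clique of order-type $\kappa + 2$.
\end{lemma}

\begin{proof}
Suppose that $\seq{\alpha_\zeta}{\zeta < \kappa + 2}$ enumerates a clique increasingly. By (C1), Lemma \ref{stabilise} applies to $\seq{f_{\alpha_\zeta}}{\zeta < \kappa}$. Let $i := \Delta(f_{\alpha_\kappa}, f_{\alpha_{\kappa + 1}})$ and let $s$ be the eventual value of $f_{\alpha_\zeta} \rest (i + 1)$ for $\zeta < \kappa$. There is a $\beta \in \{\alpha_\kappa, \alpha_{\kappa + 1}\}$ with $s \nsubseteq f_\beta$. Take $j$ as in (C2). For all sufficiently large $\zeta < \kappa$ we have $\alpha_\zeta \in (B_\beta)_s$, so the corresponding $f_{\alpha_\zeta} \rest j$ are pairwise distinct. This contradicts Lemma \ref{stabilise}.
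\end{proof}

\begin{theorem}
\label{gch}
Suppose that $\lambda$ is singular and $2^\lambda = \lambda^+$. Then
\begin{align*}
\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2.
\end{align*}
\end{theorem}

\begin{proof}
We first dispose of a case in which Sierpi\'nski's graph suffices.

\begin{claim}
If $\lambda^{<\kappa} > \lambda$, then $\lambda^+ \nrightarrow (\lambda^+, \kappa)^2$.
\end{claim}

\begin{proofofclaim}
Let $\nu := \log_\lambda(\lambda^+)$. Then $\nu < \kappa$ and $|{}^{<\nu}\lambda| = \lambda$. Take distinct $f_\alpha \in {}^\nu\lambda$ for $\alpha < \lambda^+$, and join $\alpha < \beta$ if $f_\beta \lex f_\alpha$. By Lemma \ref{stabilise} with $j = \nu$, there is no clique of order-type $\kappa$.

Let $X$ be pruned. Pick $\alpha, \gamma \in X$ with $f_\gamma \lex f_\alpha$, and let $t := f_\gamma \rest (\Delta(f_\alpha, f_\gamma) + 1)$. Every element of the large set $X_t$ above $\alpha$ is joined to $\alpha$. So no large set is independent.
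\end{proofofclaim}

From now on assume that $\lambda^{<\kappa} = \lambda$. Fix an increasing sequence $\seq{\theta_i}{i < \kappa}$ of infinite cardinals with limit $\lambda$. Write each $\beta < \lambda^+$ as a union $\bigcup_{i < \kappa} A_{\beta, i}$ with $|A_{\beta, i}| \leqslant \theta_i$. Using $2^\lambda = \lambda^+$, let $\seq{d_\xi}{\xi < \lambda^+}$ list all subsets of $\lambda^+$ of size at most $\lambda$.

We define $f_\beta \in \prod_{i < \kappa} \theta_i^+$ and $B_\beta \subseteq \beta$ by recursion on $\beta < \lambda^+$. Stage $\beta$ consists of $\kappa$ steps. At step $i$ the sequence $t := f_\beta \rest i$ is known, and we consider the sets
\begin{align}
S_\xi := S(d_\xi \cap \beta, t) \subseteq \theta_i^+ \qquad (\xi \in A_{\beta, i}).
\end{align}
There are at most $\theta_i$ of them, so we can do the following.
\begin{enumerate}
\item[(a)] Choose $f_\beta(i) < \theta_i^+$ outside all those $S_\xi$ which are bounded in $\theta_i^+$.
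\item[(b)] For those $\xi$ for which $S_\xi$ is unbounded, choose pairwise distinct ordinals $\sigma_\xi \in S_\xi$ above $f_\beta(i)$. For each such $\xi$, put into $B_\beta$ one $\alpha \in d_\xi \cap \beta$ with $\ext{t}{\sigma_\xi} \subseteq f_\alpha$.
\end{enumerate}
This defines the graph.

Condition (C1) is immediate from (b). For (C2), suppose that $s$ first differs from $f_\beta$ at $i$. An element of $(B_\beta)_s$ must have been chosen at step $i$, for a $\xi$ with $\sigma_\xi = s(i)$. Hence there is at most one such element. By Lemma \ref{no clique} there is no clique of order-type $\kappa + 2$.

Now let $X$ be large. As $\lambda^{<\kappa} = \lambda$, there is a $\xi$ such that $d_\xi$ is a subset of $X$ which meets every nonempty $X_t$. Then $S(d_\xi, t) = S(X, t)$ for all $t \in {}^{<\kappa}\lambda$. Choose $\beta \in X$ with $d_\xi \cup \{\xi\} \subseteq \beta$, and $i < \kappa$ with $\xi \in A_{\beta, i}$. At step $i$ of stage $\beta$ we have
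\begin{align*}
f_\beta(i) \in S(X, f_\beta \rest i) = S_\xi.
\end{align*}
By (a), $S_\xi$ is unbounded. By (b), $B_\beta$ meets $d_\xi \subseteq X$. So $X$ is not independent.
\end{proof}

Together with \eqref{ER} and Fact \ref{previous}\eqref{hajnal}, this gives the following.

\begin{corollary}
\label{gch corollary}
Assume $\GCH$. For every infinite cardinal $\mu$ and every ordinal $\alpha$, the relation $\mu^+ \rightarrow (\mu^+, \alpha)^2$ holds if and only if $\alpha \leqslant \cf(\mu) + 1$.
\end{corollary}

If $\lambda$ is a singular limit of strongly compact cardinals, then there are no $\lambda^+$-Aronszajn trees \cite{MS}, so Fact \ref{previous}\eqref{suslin} does not apply. On the other hand, $2^\lambda = \lambda^+$ by Solovay's theorem \cite{So}.

\begin{corollary}
If $\lambda$ is a singular limit of strongly compact cardinals, then $\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2$.
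\end{corollary}

\section{Partition Relations from Scales and Walks}

For functions on $\kappa$ we write $f <^* g$ if $f(i) < g(i)$ for all sufficiently large $i$.

\begin{definition}
Let $\seq{\lambda_i}{i < \kappa}$ be an increasing sequence of regular cardinals with limit $\lambda$. A \emph{scale} at $\lambda$ is a $<^*$-increasing and cofinal sequence of length $\lambda^+$ in a product $\prod_{i < \kappa} \lambda_i$ of this kind. The elements of $\prod_{j < i} \lambda_j$ are its \emph{nodes} of length $i$. The scale is \emph{sparse} if for every $i < \kappa$ there are fewer than $\lambda_i$ nodes of length $i$. A node $t$ of length $i$ is \emph{wide} for $X \subseteq \lambda^+$ if $S(X, t)$ is unbounded in $\lambda_i$.

We say that $\lambda$ \emph{has a $\lambda^{++}$-directed product} if, in some product of this kind, any $\lambda^+$ functions have a $<^*$-upper bound.
\end{definition}

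We use the following results, all of which are presented in \cite{Ei}.

\begin{fact}
\label{scales}
\begin{enumerate}
\item (Shelah \cite{Sh}) There is a scale at every singular cardinal.
\item (Todor\v{c}evi\'c \cite{To87}) If $\theta$ is regular, then $\theta^+ \nrightarrow [\theta^+]^2_{\theta^+}$.
\item (Todor\v{c}evi\'c, Shelah) If $\nu$ is singular and there is a scale at $\nu$ in a product of cardinals $\nu_i$ satisfying $\nu_i \nrightarrow [\nu_i]^2_{\nu_i}$, then $\nu^+ \nrightarrow [\nu^+]^2_{\nu^+}$.
\end{enumerate}
\end{fact}

Suppose that $\theta < \lambda$ is regular and that no cardinal between $\theta$ and $\lambda$ is weakly inaccessible. Since a scale remains one when restricted to an unbounded set of coordinates, Fact \ref{scales} shows by induction that
\begin{align}
\label{strong colourings}
\mu \nrightarrow [\mu]^2_\mu \text{ for every regular } \mu \text{ with } \theta < \mu < \lambda.
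\end{align}

The next lemma is standard.

\begin{lemma}
\label{wide}
Let $\seq{f_\alpha}{\alpha < \lambda^+}$ be a sparse scale in $\prod_{i < \kappa} \lambda_i$.
\begin{enumerate}
\item Suppose that to each node $t$ an ordinal $\eta(t) < \lambda_i$ is assigned, where $i$ is the length of $t$. Then every sufficiently large $\beta$ satisfies $f_\beta(i) > \eta(f_\beta \rest i)$ for all sufficiently large $i$.
\item Let $X$ be large. For every sufficiently large $\beta \in X$, the node $f_\beta \rest i$ is wide for $X$ for all sufficiently large $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
By sparseness, the supremum of $\eta$ on the nodes of length $i$ is below $\lambda_i$. This gives (1). For (2), let $\eta(t) := \sup S(X, t)$ if $t$ is not wide and $\eta(t) := 0$ otherwise, and note that $f_\beta(i) \in S(X, f_\beta \rest i)$ whenever $\beta \in X$.
\end{proof}

We now construct the substitute for an Aronszajn sequence. The functions $g_\alpha$ below are chosen as in Shelah's construction of better scales, cf.\ \cite{Sh, CFM}. Clause (2) takes over the role which the countability of the levels of an Aronszajn tree plays in \cite{CGW}.

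\begin{lemma}
\label{walks}
Suppose that $\prod_{i < \kappa} \mu_i$ is a $\lambda^{++}$-directed product. Then there are functions $g_\alpha \in \prod_{i < \kappa} \mu_i$ and ordinals $m(\alpha, \beta) < \kappa$, for $\alpha \leqslant \beta < \lambda^+$, with the following properties.
\begin{enumerate}
\item If $\alpha < \alpha' \leqslant \beta$ and $i \geqslant \max(m(\alpha, \beta), m(\alpha', \beta))$, then $g_\alpha(i) < g_{\alpha'}(i)$.
\item Let $X$ be large, and let $\mathcal{I}$ be a family of $\lambda$ pairwise disjoint intervals $[\varepsilon, \varepsilon']$ with $\varepsilon \leqslant \varepsilon' < \lambda^+$. Then there are an $I \in \mathcal{I}$ and a large $Y \subseteq X$ above $I$ such that
\begin{align*}
\sup\set{m(\alpha, \beta)}{\beta \in Y} < \kappa \text{ for every } \alpha \in I.
\end{align*}
\end{enumerate}
\end{lemma}

\begin{proof}
For each $\beta < \lambda^+$ fix a cofinal set $C_\beta \subseteq \beta$ of size less than $\lambda$, with $C_{\xi + 1} = \{\xi\}$. We choose $g_\alpha$ by recursion. For each $\beta < \lambda^+$, the ordinal $\sup\set{g_\xi(i)}{\xi \in C_\beta \cap \alpha}$ is below $\mu_i$ as soon as $\mu_i > |C_\beta|$. By directedness we can pick $g_\alpha$ such that
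\begin{align}
\label{better}
\forall \beta < \lambda^+ \; \exists j < \kappa \; \forall i \geqslant j \; \forall \xi \in C_\beta \cap \alpha : g_\xi(i) < g_\alpha(i).
\end{align}
Taking $\beta = \xi + 1$ shows that $g_\xi <^* g_\alpha$ for $\xi < \alpha$.

We define $m(\alpha, \beta)$ by recursion on $\beta$. Let $m(\alpha, \alpha) := 0$. For $\alpha < \beta$, let $m(\alpha, \beta)$ be the least $j \geqslant m(\alpha, \min(C_\beta \setminus \alpha))$ such that for all $i \geqslant j$,
\begin{align}
\label{threshold}
g_\alpha(i) < g_\beta(i) \quad \text{and} \quad \forall \xi \in C_\beta \cap \alpha : g_\xi(i) < g_\alpha(i).
\end{align}
In particular, $g_\alpha(i) \leqslant g_\beta(i)$ whenever $\alpha \leqslant \beta$ and $i \geqslant m(\alpha, \beta)$.

We prove (1) by induction on $\beta$. If $\alpha' = \beta$, it is part of \eqref{threshold}. Otherwise let $\xi := \min(C_\beta \setminus \alpha)$, so that $m(\alpha, \xi) \leqslant i$. If $\xi < \alpha'$, then $g_\alpha(i) \leqslant g_\xi(i) < g_{\alpha'}(i)$, by \eqref{threshold} for $\alpha'$ and $\beta$. If $\xi \geqslant \alpha'$, then $\xi = \min(C_\beta \setminus \alpha')$. So $m(\alpha', \xi) \leqslant i$ as well, and the induction hypothesis for $\xi$ applies.

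For (2), fix $\delta^* < \lambda^+$ above all intervals in $\mathcal{I}$.

\begin{claim}
For every $\beta > \delta^*$ there are an interval $I = [\varepsilon, \varepsilon'] \in \mathcal{I}$, an ordinal $\delta \in (\varepsilon', \delta^*]$ and a $j < \kappa$ such that
\begin{align*}
m(\alpha, \beta) \leqslant \max(j, m(\varepsilon, \alpha), m(\alpha, \delta)) \text{ for all } \alpha \in I.
\end{align*}
\end{claim}

\begin{proofofclaim}
Consider the walk $\beta = \beta_0 > \dots > \beta_r = \delta^*$, where $\beta_{p + 1} := \min(C_{\beta_p} \setminus \delta^*)$. The set $\bigcup_{p < r} C_{\beta_p}$ has size less than $\lambda$, so it is disjoint from some $I = [\varepsilon, \varepsilon'] \in \mathcal{I}$. Let $\ell < r$ be least such that $C_{\beta_\ell}$ meets $[\varepsilon, \delta^*]$. It exists because $\delta^* \in C_{\beta_{r - 1}}$. Put $\delta := \min(C_{\beta_\ell} \setminus \varepsilon)$. Then $\varepsilon' < \delta \leqslant \delta^*$, and every $\alpha \in I$ satisfies
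\begin{align}
\label{same steps}
& \min(C_{\beta_p} \setminus \alpha) = \beta_{p + 1} \text{ for } p < \ell, \qquad \min(C_{\beta_\ell} \setminus \alpha) = \delta, \\
\label{same traces}
& C_{\beta_p} \cap \alpha = C_{\beta_p} \cap \varepsilon \text{ for } p \leqslant \ell.
\end{align}
By \eqref{better} there is a $j < \kappa$ such that for all $i \geqslant j$ and $p \leqslant \ell$,
\begin{align*}
g_\delta(i) < g_{\beta_p}(i) \quad \text{and} \quad \forall \xi \in C_{\beta_p} \cap \varepsilon : g_\xi(i) < g_\varepsilon(i).
\end{align*}
Let $\alpha \in I$ and $k := \max(j, m(\varepsilon, \alpha), m(\alpha, \delta))$. For $i \geqslant k$ we have $g_\varepsilon(i) \leqslant g_\alpha(i) \leqslant g_\delta(i)$. By \eqref{same traces} and the choice of $j$, condition \eqref{threshold} holds for $\alpha$ and $\beta_p$ whenever $i \geqslant k$ and $p \leqslant \ell$. Starting from $m(\alpha, \delta) \leqslant k$ and using \eqref{same steps}, we obtain $m(\alpha, \beta_p) \leqslant k$ for $p = \ell, \ell - 1, \dots, 0$ in turn.
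\end{proofofclaim}

There are only $\lambda$ triples $(I, \delta, j)$, so one of them serves all $\beta$ in some large set $Y \subseteq X \setminus (\delta^* + 1)$. This proves (2).
\end{proof}

\begin{theorem}
\label{directed}
Suppose that the singular cardinal $\lambda$ is not a limit of weakly inaccessible cardinals, and that $\theta^\nu < \lambda$ for all $\theta < \lambda$ and $\nu < \cf(\lambda)$. If $\lambda$ has a $\lambda^{++}$-directed product, then $\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2$.
\end{theorem}

Note that the assumption on $\theta^\nu$ holds automatically when $\cf(\lambda) = \omega$.

\begin{proof}
Let $\mu_i$, $g_\alpha$ and $m$ be as in Lemma \ref{walks}. Take a scale at $\lambda$ and restrict it to a sufficiently thin unbounded set of coordinates. By our assumptions and \eqref{strong colourings}, this yields a sparse scale $\seq{h_\alpha}{\alpha < \lambda^+}$ in a product $\prod_{i < \kappa} \lambda_i$ such that $\lambda_i > \max(\kappa, \mu_i)$ and $\lambda_i \nrightarrow [\lambda_i]^2_\kappa$ for all $i$. Let $c_i : [\lambda_i]^2 \to \kappa$ witness the last relation. Using ordinal arithmetic, put
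\begin{align}
f_\alpha(i) := \mu_i \cdot h_\alpha(i) + g_\alpha(i).
\end{align}
Then $h_\alpha(i) \leqslant f_\alpha(i) < \lambda_i$, and $h_\alpha(i) < h_\beta(i)$ implies $f_\alpha(i) < f_\beta(i)$. So the $f_\alpha$ form a sparse scale as well. Moreover, $f_\alpha(i)$ determines $g_\alpha(i)$.

For $\alpha < \beta$ and $i = \Delta(f_\alpha, f_\beta)$, we join $\alpha$ to $\beta$ if and only if
\begin{align}
\label{edges}
f_\beta(i) < f_\alpha(i) \quad \text{and} \quad m(\alpha, \beta) \leqslant c_i(f_\beta(i), f_\alpha(i)).
\end{align}
Clearly (C1) holds. For (C2), suppose that $s$ first differs from $f_\beta$ at $i$ and that $(B_\beta)_s$ is nonempty. Let $j := c_i(f_\beta(i), s(i))$. Then $m(\alpha, \beta) \leqslant j$ for all $\alpha \in (B_\beta)_s$. By Lemma \ref{walks}(1), the map $\alpha \mapsto g_\alpha(j)$ is injective on this set, and hence so is $\alpha \mapsto f_\alpha \rest (j + 1)$. By Lemma \ref{no clique} there is no clique of order-type $\kappa + 2$.

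It remains to find an edge in an arbitrary pruned set $X$. There are $\lambda$ nodes, so for every $\varepsilon < \lambda^+$ some interval $[\varepsilon, \varepsilon']$ meets all nonempty $X_t$. Let $\mathcal{I}$ consist of $\lambda$ pairwise disjoint intervals with this property, and take $I$ and $Y$ as in Lemma \ref{walks}(2).

By Lemma \ref{wide} some node $t$, say of length $i$, is wide for $Y$. For each $\sigma \in S(Y, t)$ choose $\alpha_\sigma \in X \cap I$ with $\ext{t}{\sigma} \subseteq f_{\alpha_\sigma}$, and let
\begin{align*}
j_\sigma := \sup\set{m(\alpha_\sigma, \beta)}{\beta \in Y} < \kappa.
\end{align*}
As $\kappa < \lambda_i$, there is a set $R \subseteq S(Y, t)$ of size $\lambda_i$ on which $j_\sigma$ has a constant value $j$. Find $\tau < \sigma$ in $R$ with $c_i(\tau, \sigma) = j$, and $\beta \in Y$ with $\ext{t}{\tau} \subseteq f_\beta$. Then $\alpha_\sigma < \beta$, and this pair satisfies \eqref{edges}.
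\end{proof}

If there is no $\lambda^{++}$-directed product, then Shelah's pcf theory makes the covering numbers small.

\begin{lemma}
\label{dichotomy}
Let $\lambda = \aleph_\delta$ with $\delta < \lambda$, and suppose that $\lambda = \aleph_\omega$ or that $\lambda$ is a strong limit. If $\lambda$ has no $\lambda^{++}$-directed product, then $\cf([\lambda]^\theta) \leqslant \lambda^+$ for all cardinals $\theta$ with $|\delta| \leqslant \theta < \lambda$.
\end{lemma}

\begin{proof}
Let $A$ be the set of regular cardinals strictly between $\theta$ and $\lambda$, so that $|A| \leqslant \theta$. Let $J_{<\nu}$ be the ideal of sets $E \subseteq A$ with $\pcf(E) \subseteq \nu$. We use three theorems of Shelah, cf.\ \cite[Sections 3--5]{AM}:
\begin{enumerate}
\item $\prod A$ is $\lambda^{++}$-directed modulo $J_{<\lambda^{++}}$;
\item $J_{<\lambda^{++}}$ is generated over $J_{<\lambda^+}$ by a single set $E$;
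\item $\cf([\lambda]^\theta) = \max\pcf(A)$.
\end{enumerate}
A bounded subset of $A$ has a product of size less than $\lambda$. An unbounded one carries an ultrafilter containing its final segments, and the corresponding ultraproduct has cofinality above $\lambda$. So $J_{<\lambda^+}$ is the ideal of bounded sets.

Suppose that $\cf([\lambda]^\theta) > \lambda^+$. By (3) we have $A \notin J_{<\lambda^{++}}$, so $A \setminus E$ is unbounded. Let $A'$ be a cofinal subset of $A \setminus E$ of order-type $\kappa$. By (2), the subsets of $A'$ in $J_{<\lambda^{++}}$ are bounded. By (1), $\prod A'$ is a $\lambda^{++}$-directed product.
\end{proof}

\begin{corollary}
\label{strong limit}
Let $\lambda$ be a singular strong limit cardinal with $\lambda < \aleph_\lambda$. Then $\lambda^+ \rightarrow (\lambda^+, \alpha)^2$ holds if and only if $\alpha \leqslant \cf(\lambda) + 1$.
\end{corollary}

\begin{proof}
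The positive relation is \eqref{ER}. Write $\lambda = \aleph_\delta$. All weakly inaccessible cardinals below $\lambda$ are below $\delta$, so Theorem \ref{directed} applies if $\lambda$ has a $\lambda^{++}$-directed product. If it has none, then Lemma \ref{dichotomy} with $\theta = |\delta|$ gives
\begin{align*}
2^\lambda = \lambda^\kappa \leqslant \cf([\lambda]^\theta) \cdot 2^\theta \leqslant \lambda^+,
\end{align*}
and Theorem \ref{gch} applies.
\end{proof}

\section{Partition Relations at $\aleph_{\omega + 1}$ and Cardinal Characteristics}

In this section $\lambda = \aleph_\omega$, and $\lambda$ need not be a strong limit. In view of Theorem \ref{directed} we only have to deal with the case that $\lambda$ has no $\lambda^{++}$-directed product. Lemma \ref{dichotomy}, applied to each ordinal in $[\lambda, \lambda^+)$, then gives
\begin{align}
\label{cov}
\cf([\lambda^+]^\theta) = \lambda^+ \text{ for every infinite } \theta < \lambda.
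\end{align}
This allows us to guess separately at each node and to assemble the guesses afterwards.

\begin{lemma}
\label{assemble}
Assume \eqref{cov}, and let $\seq{\theta_i}{i < \omega}$ be a strictly increasing sequence of infinite cardinals below $\lambda$.
\begin{enumerate}
\item There is a scale in $\prod_{i < \omega} \theta_i^+$. It has at most $\theta_i$ nodes of length $i$, and so is sparse.
\item There are nonempty sets $N_{\beta, i} \subseteq \lambda^+$ of size at most $\theta_i$, for $\beta < \lambda^+$ and $i < \omega$, with the following property. Given sets $Z_i \subseteq \lambda^+$ with $|Z_i| \leqslant \theta_i$, every sufficiently large $\beta$ satisfies $Z_i \subseteq N_{\beta, i}$ for all but finitely many $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write each $\beta < \lambda^+$ as an increasing union of sets $A_{\beta, i}$ with $|A_{\beta, i}| \leqslant \theta_i$. Let $\set{Q_\xi}{\xi < \lambda^+}$ be cofinal in $[\lambda^+]^{\aleph_0}$.

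For (1), choose $f_\beta(i) < \theta_i^+$ recursively, above $\sup(Q_\beta \cap \theta_i^+)$ and above $f_\alpha(i)$ for all $\alpha \in A_{\beta, i}$. The resulting sequence is $<^*$-increasing, and $f_\beta$ dominates every element of the product whose range is included in $Q_\beta$. For $i > 0$ there are $\theta_{i - 1}^+ \leqslant \theta_i$ nodes of length $i$.

For (2), let $\set{P_\gamma}{\gamma < \lambda^+}$ be a family of subsets of $\lambda^+$ which includes a cofinal subset of each $[\lambda^+]^{\theta_i}$, and put
\begin{align*}
N_{\beta, i} := \{0\} \cup \bigcup\set{P_\gamma}{|P_\gamma| \leqslant \theta_i \text{ and } \gamma \in Q_\xi \text{ for some } \xi \in A_{\beta, i}}.
\end{align*}
Given the sets $Z_i$, choose $\gamma_i$ with $Z_i \subseteq P_{\gamma_i}$ and $|P_{\gamma_i}| = \theta_i$, and then $\xi$ with $\set{\gamma_i}{i < \omega} \subseteq Q_\xi$. Every $\beta > \xi$ is as required.
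\end{proof}

We also need rectangular colourings. The following is due to Shelah and Moore, and a uniform proof is given by Rinot and Todor\v{c}evi\'c in \cite{RiT}.

\begin{fact}
\label{rectangular}
For every infinite regular $\theta$ there is a colouring $c : [\theta^+]^2 \to \theta$ such that for all unbounded $T, R \subseteq \theta^+$ and all $\nu < \theta$ there are $\tau \in T$ and $\sigma \in R$ with $\tau < \sigma$ and $c(\tau, \sigma) = \nu$.
\end{fact}

\begin{theorem}
\label{unbounding}
Suppose that $\mathfrak{b}_{\aleph_n} \leqslant \aleph_{\omega + 1}$ for infinitely many $n$. Then
\begin{align*}
\aleph_{\omega + 1} \nrightarrow (\aleph_{\omega + 1}, \omega + 2)^2.
\end{align*}
\end{theorem}

\begin{proof}
We may assume \eqref{cov}. Choose infinite cardinals $\theta_0 < \theta_1 < \dots < \lambda$ such that $\lambda_i := \theta_i^+$ satisfies $\mathfrak{b}_{\lambda_i} \leqslant \lambda^+$. Take a scale $\seq{f_\alpha}{\alpha < \lambda^+}$ and sets $N_{\beta, i}$ from Lemma \ref{assemble}.

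\begin{claim}
\label{agree}
For each $i$ there are functions $w^i_\xi : \lambda_i \to \lambda^+$, for $\xi < \lambda^+$, such that every function from an unbounded subset of $\lambda_i$ to $\lambda^+$ agrees with some $w^i_\xi$ on an unbounded set.
\end{claim}

\begin{proofofclaim}
Let $\mathcal{P}$ be cofinal in $[\lambda^+]^{\lambda_i}$ and of size $\lambda^+$. Let $\mathcal{V}$ be an unbounded family of at most $\lambda^+$ non-decreasing functions in ${}^{\lambda_i}\lambda_i$. Fix bijections $\pi_P : \lambda_i \to P$ for $P \in \mathcal{P}$, and surjections $e_\eta : \theta_i \to \eta + 1$ for $\eta < \lambda_i$. We let the $w^i_\xi$ list the functions
\begin{align*}
\sigma \longmapsto \pi_P\big(e_{v(\sigma)}(\nu)\big) \qquad (P \in \mathcal{P},\ v \in \mathcal{V},\ \nu < \theta_i).
\end{align*}

Let $S \subseteq \lambda_i$ be unbounded and $u : S \to \lambda^+$. Pick $P \in \mathcal{P}$ with $\ran(u) \subseteq P$, and let $\bar{u} := \pi_P^{-1} \circ u$. Some $v \in \mathcal{V}$ satisfies $v(\rho) \geqslant \bar{u}(\min(S \setminus \rho))$ for unboundedly many $\rho$. As $v$ is non-decreasing, $v(\sigma) \geqslant \bar{u}(\sigma)$ for unboundedly many $\sigma \in S$. Each such $\sigma$ has $\bar{u}(\sigma) = e_{v(\sigma)}(\nu)$ for some $\nu < \theta_i$, and one $\nu$ works for unboundedly many of them.
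\end{proofofclaim}

Let $c_i : [\lambda_i]^2 \to \theta_i$ be as in Fact \ref{rectangular}, and list $N_{\beta, i}$ as $\seq{\xi(\beta, i, \nu)}{\nu < \theta_i}$. Let $\alpha < \beta$, and write $i = \Delta(f_\alpha, f_\beta)$, $\tau = f_\beta(i)$ and $\sigma = f_\alpha(i)$. We join $\alpha$ to $\beta$ if and only if
\begin{align}
\label{b edges}
\tau < \sigma \quad \text{and} \quad \alpha = w^i_{\xi(\beta, i, c_i(\tau, \sigma))}(\sigma).
\end{align}
Condition (C1) holds. So does (C2), because $\alpha$ is determined by $\beta$, $i$ and $\sigma$. Hence there is no clique of order-type $\omega + 2$.

Let $X$ be large. For every node $t$ which is wide for $X$, say of length $i$, we make three choices. First, choose
\begin{align}
\label{selector}
u_t : S(X, t) \to X \quad \text{with} \quad \ext{t}{\sigma} \subseteq f_{u_t(\sigma)} \text{ for all } \sigma \in S(X, t).
\end{align}
Second, by Claim \ref{agree}, choose $\xi_t$ such that $u_t$ and $w^i_{\xi_t}$ agree on an unbounded set $R_t$. Third, choose $\eta(t) < \lambda_i$ such that
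\begin{align*}
\set{c_i(\tau, \sigma)}{\tau < \sigma \in R_t} = \theta_i \quad \text{whenever } \eta(t) < \tau < \lambda_i.
\end{align*}
If there were no such $\eta(t)$, then unboundedly many $\tau$ would omit the same colour, contrary to Fact \ref{rectangular}. For the other nodes let $\eta(t) := 0$.

Let $Z_i$ be the set of all $\xi_t$ for wide $t$ of length $i$. By Lemmas \ref{wide} and \ref{assemble} there are a $\beta \in X$ above the ranges of all $u_t$ and an $i < \omega$ such that $t := f_\beta \rest i$ is wide for $X$, $f_\beta(i) > \eta(t)$ and $Z_i \subseteq N_{\beta, i}$. Write $\xi_t = \xi(\beta, i, \nu)$, and find $\sigma \in R_t$ above $f_\beta(i)$ with $c_i(f_\beta(i), \sigma) = \nu$. By \eqref{b edges}, the element $u_t(\sigma)$ of $X$ is joined to $\beta$.
\end{proof}

With the stick number, the guesses are subsets of $X$, and no auxiliary colouring is needed.

\begin{theorem}
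\label{stick}
Suppose that $\stick(\aleph_n) \leqslant \aleph_{\omega + 1}$ for infinitely many $n$. Then
\begin{align*}
\aleph_{\omega + 1} \nrightarrow (\aleph_{\omega + 1}, \omega + 2)^2.
\end{align*}
\end{theorem}

\begin{proof}
Again we may assume \eqref{cov}. Choose infinite cardinals $\theta_0 < \theta_1 < \dots < \lambda$ with $\stick(\theta_i) \leqslant \lambda^+$, and take $f_\alpha$ and $N_{\beta, i}$ from Lemma \ref{assemble}. Copy a witness for $\stick(\theta_i)$ to each member of a cofinal subset of $[\lambda^+]^{\theta_i^+}$ of size $\lambda^+$. This gives sets $W^i_\xi \subseteq \lambda^+$ of size $\theta_i$, for $\xi < \lambda^+$, such that every subset of $\lambda^+$ of size $\theta_i^+$ includes one of them.

Fix $\beta < \lambda^+$ and $i > 0$. Consider those $\xi \in N_{\beta, i}$ for which $\alpha \mapsto f_\alpha(i)$ is injective on $W^i_\xi$. There are at most $\theta_i$ of them, so we can choose $\alpha_\xi \in W^i_\xi$ such that the ordinals $f_{\alpha_\xi}(i)$ are pairwise distinct. We put $\alpha_\xi$ into $B_\beta$ if
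\begin{align}
\label{stick edges}
\alpha_\xi < \beta, \qquad \Delta(f_{\alpha_\xi}, f_\beta) = i - 1 \qquad \text{and} \qquad f_\beta \lex f_{\alpha_\xi}.
\end{align}
Condition (C1) holds. If $s$ first differs from $f_\beta$ at $i - 1$, then $\alpha \mapsto f_\alpha(i)$ is injective on $(B_\beta)_s$, which gives (C2). So there is no clique of order-type $\omega + 2$.

Let $X$ be large. For every node $s$ which is wide for $X$, say of length $i$, take $u_s$ as in \eqref{selector} and choose $\xi_s$ with $W^i_{\xi_s} \subseteq \ran(u_s)$. Then $\alpha \mapsto f_\alpha(i)$ is injective on $W^i_{\xi_s}$. Let $Z_i$ be the set of all $\xi_s$ for wide $s$ of length $i$. For any node $t$, say of length $k$, put
\begin{align*}
R_t := \set{\sigma < \theta_k^+}{\ext{t}{\sigma} \text{ is wide for } X}.
\end{align*}
Let $\eta(t) := \sup R_t$ if $R_t$ is bounded in $\theta_k^+$, and $\eta(t) := 0$ otherwise.

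By Lemmas \ref{wide} and \ref{assemble} there are a $\beta \in X$ above the ranges of all $u_s$ and an $i > 0$ such that $Z_i \subseteq N_{\beta, i}$, the node $f_\beta \rest i$ is wide for $X$, and $f_\beta(i - 1) > \eta(t)$ for $t := f_\beta \rest (i - 1)$. Since $f_\beta(i - 1) \in R_t$, the set $R_t$ is unbounded. Pick $\sigma \in R_t$ above $f_\beta(i - 1)$ and let $s := \ext{t}{\sigma}$. Then $\xi_s \in N_{\beta, i}$, so a point $\alpha_{\xi_s} \in W^i_{\xi_s} \subseteq X_s \cap \beta$ was chosen for $\beta$ and $i$. It satisfies \eqref{stick edges}, so $X$ is not independent.
\end{proof}

\begin{corollary}
\label{necessary}
If $\aleph_{\omega + 1} \rightarrow (\aleph_{\omega + 1}, \omega + 2)^2$, then for all but finitely many $n$,
\begin{align*}
\cf([\aleph_\omega]^{\aleph_0}) = \aleph_{\omega + 1} < \min(\mathfrak{b}_{\aleph_n}, \stick(\aleph_n)).
\end{align*}
\end{corollary}

\section{Questions}

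By Corollary \ref{necessary}, a model of $\aleph_{\omega + 1} \rightarrow (\aleph_{\omega + 1}, \omega + 2)^2$ would have $2^{\aleph_n} > \aleph_{\omega + 1}$ for some $n$. By Fact \ref{previous}\eqref{suslin} it would have no $\aleph_{\omega + 1}$-Suslin tree. We have not been able to rule out such a model.

\begin{question}
Is $\aleph_{\omega + 1} \nrightarrow (\aleph_{\omega + 1}, \omega + 2)^2$ a theorem of $\ZFC$?
\end{question}

In Corollary \ref{strong limit}, the assumption $\lambda < \aleph_\lambda$ was used to obtain the colourings $c_i$ and to compute covering numbers. Theorem \ref{gch} does not need it.

\begin{question}
Does $\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2$ hold for singular strong limit cardinals $\lambda = \aleph_\lambda$ with $2^\lambda > \lambda^+$?
\end{question}

The proof of Theorem \ref{gch} guesses a subset of $X$ which meets every nonempty $X_t$. This appears to be more than the stick principle at $\lambda$ provides.

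\begin{question}
For singular $\lambda$, does $\stick(\lambda) = \lambda^+$ imply $\lambda^+ \nrightarrow (\lambda^+, \cf(\lambda) + 2)^2$?
\end{question}

\end{document}
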